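\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{blanket}[theorem]{Blanket Assumption}

\newcommand{\rL}{\mathbf L}
\newcommand{\rW}{\mathbf W}
\newcommand{\gN}{\mathfrak N}
\newcommand{\dP}{\mathbb P}
\newcommand{\dQ}{\mathbb Q}
\newcommand{\dB}{\mathbb B}
\newcommand{\dC}{\mathbb C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\dn}{2^\omega}
\newcommand{\om}{\omega}
\newcommand{\sq}{\subseteq}
\newcommand{\bez}{\smallsetminus}
\newcommand{\pu}{\varnothing}
\newcommand{\res}{{\restriction}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\ZF}{\mathbf{ZF}}
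\newcommand{\ZFC}{\mathbf{ZFC}}
\newcommand{\DC}{\mathbf{DC}}
\newcommand{\Unif}{\mathbf{Unif}}
\newcommand{\LM}{\mathbf{LM}}
\newcommand{\BP}{\mathbf{BP}}
\newcommand{\PSP}{\mathbf{PSP}}
\newcommand{\OD}{\mathrm{OD}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\hgt}{hgt}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Nb}{Nb}

\begin{document}

\title{Full uniformization in a model where\\ all sets are Lebesgue measurable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Starting from a Mahlo cardinal, we define a model of $\ZF+\DC$ in which every planar set can be uniformized, and every set of reals is Lebesgue measurable and has the perfect set property. We also prove that the Mahlo cardinal is necessary. Thus the combination of uniformization and measurability, which yields $0^\#$ once the Baire property is added to it, can hold in a submodel of a generic extension of $\rL$.
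\end{abstract}

\section{Introduction}

A function $F$ \emph{uniformizes} a set $P\sq\dn\times\dn$ if $F\sq P$ and $\dom F=\dom P$. Behind Luzin's uniformization problem \cite{luz} there is a general question: how far can one choose points in the cross-sections of planar sets without producing the pathological sets which come with the axiom of choice? We consider the following statements.
\begin{description}
\item[$\Unif$:] every set $P\sq\dn\times\dn$ can be uniformized.
\item[$\LM$:] every set of reals is Lebesgue measurable.
\item[$\BP$:] every set of reals has the Baire property.
\item[$\PSP$:] every uncountable set of reals has a perfect subset.
\end{description}

Solovay \cite{sol} obtained a model of $\ZF+\DC+\LM+\BP+\PSP$ from an inaccessible cardinal. In that model any planar set can be uniformized off a null set. However $\Unif$ fails there, already for the $\varPi^1_2$ set $\{\ang{x,y}:y\notin\rL[x]\}$. Kanovei and Lyubetsky \cite{kl} showed that the size of the cross-sections is not the only obstacle: in a CCC extension of $\rL$, a $\varPi^1_2$ set with countable cross-sections may have no ROD (real-ordinal definable) uniformization. On the positive side, Hoffelner \cite{hof} has recently forced $\varPi^1_n$ uniformization over $\rL$ for any given $n\ge3$. His extensions preserve $\om_1^\rL$, and therefore contain non-measurable projective sets.

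Uniformization does coexist with all three regularity properties, for instance under the determinacy of games on reals, but this is known to be expensive. Woodin \cite{woo} proved that the projective forms of $\Unif$, $\LM$ and $\BP$ together imply that all reals have sharps. His conjecture that they imply projective determinacy became the 12th Delfino problem \cite{cl}. Steel refuted it, and the exact strength, determined by Hauser and Schindler \cite{hs}, involves infinitely many strong cardinals. On the other hand, measurability does not imply the Baire property (Shelah \cite{sh85}; see Friedman and Schrittesser \cite{fs} for projective sets). Yet all the earlier models of $\Unif+\LM$ known to us satisfy $\BP$ as well. This leads to the following.

\begin{question}\label{q1}
Does $\Unif+\LM$ by itself require large cardinals incompatible with the axiom of constructibility? What is its consistency strength?
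\end{question}

A related question on projective sets is raised in \cite[Question 6]{hm}. Our main theorem answers the first part of Question~\ref{q1} in the negative.

\begin{theorem}\label{T1}
Assume that $\kappa$ is a Mahlo cardinal in $\rL$. Then a suitable set-generic extension of $\rL$ has an inner model of
\[
\ZF+\DC+\Unif+\LM+\PSP
\]
in which $\om_1=\kappa$.
\end{theorem}

The next theorem shows that the hypothesis is optimal and that $\BP$ cannot be added to the conclusion. Its second claim is an adaptation of Woodin's argument, and we include the short proof for the sake of comparison.

\begin{theorem}[$\ZF+\DC$]\label{T2}
Assume that $\Unif$ holds and there is no injection of $\om_1$ into $\dn$. Then
\begin{enumerate}
\item[\rm(i)] $\om_1$ is a Mahlo cardinal in $\rL$;
\item[\rm(ii)] if $\BP$ also holds then $0^\#$ exists.
\end{enumerate}
\end{theorem}

Each of $\PSP$ and $\LM$ rules out an injection of $\om_1$ into $\dn$. For $\PSP$ this is classical, and for $\LM$ it is a theorem of Shelah \cite{sh84}; see also Raisonnier \cite{rai}. Hence we obtain the answer to the second part of Question~\ref{q1}.

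\begin{corollary}
The following theories are equiconsistent:
\begin{enumerate}
\item[\rm(a)] $\ZFC$ + there is a Mahlo cardinal;
\item[\rm(b)] $\ZF+\DC+\Unif+\LM$;
\item[\rm(c)] $\ZF+\DC+\Unif+\PSP$;
\item[\rm(d)] $\ZF+\DC+\Unif+\LM+\PSP+\neg\,\BP$.
\end{enumerate}
\end{corollary}

The model for Theorem~\ref{T1} cannot be of the usual form $\rL(\mathbb R)$, nor can it consist of the hereditarily ROD sets of some universe. Indeed if an $\OD(z)$ function $F$ uniformizes $\{\ang{x,y}:y\notin\OD(x)\}$ then $z\notin\dom F$, so that all reals are $\OD(z)$. We rather adjoin generic uniformizing functions to the Solovay model, by a $\sigma$-closed forcing whose conditions consist of Borel functions with $\sigma$-compact domains, and then pass to a symmetric submodel.

The general method of $\sigma$-closed forcing over the Solovay model has been extensively developed by Larson and Zapletal \cite{lz}. Our saturated conditions are relatives of their balanced conditions, and our proof of $\PSP$ follows their pattern. The main new difficulty is measurability. To prove it we have to amalgamate a family of conditions indexed by a set of \emph{positive measure}, and the members of such a family cannot be mutually generic. This is overcome by means of the compact hulls of Section~\ref{hulls}.

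We do not claim that the functions which uniformize projective sets in our model are themselves projective. It would be interesting to know whether this can be achieved without $0^\#$. The strength of $\ZF+\DC+\Unif+\BP$ alone, where an $\om_1$-sequence of reals is not excluded, is also not determined here.

\section{The Levy--Solovay model}\label{solo}

By \emph{reals} we mean points of $\dn$. Measure-theoretic notions refer to the usual product measure on $\dn$. Finite and countable tuples of reals are coded by single reals in a fixed recursive way. A compact set $K\sq\dn$ is coded by its tree $\{y\res n:y\in K,\ n<\om\}$, and an analytic set is coded by means of a fixed universal $\varSigma^1_1$ set.

Let $\kappa$ be Mahlo in $\rL$, let $G\sq\Col(\om,{<}\kappa)$ be generic over $\rL$, and put $\rW=\rL[G]$. \textbf{In Sections \ref{solo}--\ref{almost} we argue in $\rW$.}

A \emph{small model} is a model $M=\rL[a]$, where $a$ is a countable set of ordinals. For instance, $\rL[G\res\alpha]$ is small for any $\alpha<\kappa$. We use the following facts from \cite{sol}; see also \cite[Chapter 26]{jech}.

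\begin{enumerate}
\item[(S1)] $\om_1=\kappa$, and every countable sequence of ordinals belongs to some $\rL[G\res\alpha]$, $\alpha<\kappa$, hence to $\rL[x]$ for some real $x$. Therefore every countable sequence of ROD sets is ROD.
\item[(S2)] If $M$ is small then $\kappa$ is inaccessible in $M$, and $\rW$ is a $\Col(\om,{<}\kappa)$-generic extension of $M$. A formula with parameters in $M$ holds in $\rW$ iff it is forced over $M$ by the empty condition.
\item[(S3)] Every ROD set of reals is measurable. If $P\sq\dn\times\dn$ is ROD then there is a Borel map $h$ with $\ang{r,h(r)}\in P$ for almost all $r\in\dom P$.
\end{enumerate}

In particular, if $M$ is small then almost all reals are random over $M$. If a forcing notion has cardinality less than $\kappa$ in $M$, then it has only countably many subsets in $M$, so that each of its conditions belongs to a filter generic over $M$.

\begin{lemma}\label{names}
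Let $M$ be small, and let $\varphi(r,c)$ be a formula with parameters in $M$ such that for every real $r$ there is a real $c$ with $\varphi(r,c)$. Let $\dB$ be the random forcing of $M$. Then there are a forcing $\dC=\Col(\om,{<}\beta)$, $\beta<\kappa$, and a $(\dB\times\dC)$-name $\dot c\in M$ of a real, such that $\varphi(r,\dot c[r,g])$ holds whenever $r$ is random over $M$ and $g\sq\dC$ is generic over $M[r]$.
\end{lemma}

\begin{proof}
Apply (S2) to the models $M[r]$, where $r$ is random over $M$. We see that $\dB\times\Col(\om,{<}\kappa)$ forces $\exists c\,\varphi(\dot r,c)$ over $M$. Choose a name $\dot c$ of a witness. By the $\kappa$-chain condition we may take it to be a $(\dB\times\Col(\om,{<}\beta))$-name for some $\beta<\kappa$. If $r,g$ are as indicated, then the remaining part of the collapse forces $\varphi(r,\dot c[r,g])$ over the small model $M[r][g]$. This remaining part is forcing equivalent to $\Col(\om,{<}\kappa)$, and so the formula is true by (S2).
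\end{proof}

\section{The forcing}\label{forcing}

\begin{definition}
Let $\dQ$ be the set of all functions $f:X\to\dn$ such that $X\sq\dn$ is $\sigma$-compact (possibly empty) and the graph of $f$ is analytic, or equivalently Borel. Put
\[
f'\le f\quad\text{iff}\quad f\sq f'\ \text{ and }\ \dom f'\bez\dom f\ \text{ is $\sigma$-compact}.
\]
\end{definition}

This is a partial order with the largest element $\pu$. The union of a decreasing $\om$-sequence in $\dQ$ belongs to $\dQ$ and is a lower bound of the sequence.

We are going to adjoin many generic functions. Each of them will uniformize a set defined from countably many earlier ones. An index specifies those earlier functions, the definition of the set, and the number of a copy.

\begin{definition}
By induction on $\eta<\om_1$, let $I_\eta$ be the set of all triples $\xi=\ang{t,A,i}$ such that
\begin{itemize}
\item $t$ is a sequence, of length at most $\om$, of elements of $\bigcup_{\zeta<\eta}I_\zeta$;
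\item $A\sq\dQ^{\dom t}\times\dn\times\dn$ is a ROD set;
\item $i<\om_1$.
\end{itemize}
Elements of $I=\bigcup_{\eta<\om_1}I_\eta$ are called \emph{indices}, and $\rank\xi$ is the least $\eta$ with $\xi\in I_\eta$. A set $s\sq I$ is \emph{closed} if $\ran t\sq s$ whenever $\ang{t,A,i}\in s$. Its \emph{height} is $\hgt s=\sup\{\rank\xi+1:\xi\in s\}$.
\end{definition}

Every countable sequence of indices can serve as $t$, and every countable set of indices is contained in a countable closed one. If $\xi=\ang{t,A,i}$ then let $u(\xi)$ be the least closed set containing $\ran t$. It is countable, and $\hgt u(\xi)\le\rank\xi$. In particular $\xi\notin u(\xi)$.

\begin{definition}
Maps $p:I\to\dQ$ are ordered componentwise. The \emph{support} of $p$ is $|p|=\{\xi:p(\xi)\ne\pu\}$. If $\xi=\ang{t,A,i}$ then put
\[
R_\xi(p)=\bigl\{\ang{x,y}:\exists\vec f\ \bigl(\ang{\vec f,x,y}\in A\ \land\ \forall k\in\dom t\ (p(t(k))\le f_k)\bigr)\bigr\}.
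\]
The forcing $\dP$ consists of all maps $p:I\to\dQ$ with countable support, such that $p(\xi)\sq R_\xi(p)$ for all $\xi$. If $s\sq I$ is closed then $\dP_s=\{p\in\dP:|p|\sq s\}$, and $p\res s$ is the map equal to $p$ on $s$ and to $\pu$ elsewhere.
\end{definition}

The sets $I$ and $\dP$ are OD. It follows from (S1) that every index, every countable set of indices, and every condition in $\dP$ is ROD. The set $R_\xi(p)$ depends only on $p\res u(\xi)$, and
\begin{equation}\label{mono}
q\le p\quad\text{implies}\quad R_\xi(p)\sq R_\xi(q).
\end{equation}
By the \emph{union} of a family of conditions we mean its componentwise union. If such a union $q$ is a map $I\to\dQ$ with countable support and lies below each member of the family, then $q\in\dP$ by \eqref{mono}. This immediately yields the next lemma.

\begin{lemma}\label{basic}
Let $s\sq I$ be closed.
\begin{enumerate}
\item[\rm(i)] In $\dP$ and in $\dP_s$, the union of a decreasing sequence of countable length is its lower bound.
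\item[\rm(ii)] If $p\in\dP$ then $p\res s\in\dP_s$. If $q\in\dP$, $q\le p\res s$, and $|p|\cap|q|\sq s$, then $p$ and $q$ are compatible. In particular $\dP_s$ is a complete subforcing of $\dP$.\qed
\end{enumerate}
\end{lemma}

Call a permutation $\pi$ of $I$ a \emph{symmetry} if it sends each index $\ang{t,A,i}$ to an index of the form $\ang{\pi\circ t,A,i'}$. Put $\pi p=p\circ\pi^{-1}$. Then $R_{\pi\xi}(\pi p)=R_\xi(p)$, so that $\pi$ acts as an automorphism of $\dP$. Symmetries form a group and preserve the closedness of sets.

\begin{lemma}\label{sym}
Let $s,v,w\sq I$ be countable and let $s$ be closed. There is a symmetry $\pi$, equal to the identity on $s$, such that $\pi[v]\cap w\sq s$.
\end{lemma}

\begin{proof}
Let $J\sq\om_1$ be the countable set of third terms of the indices in $s\cup w$. For each pair $t,A$ choose a permutation $h_{tA}$ of $\om_1$ which fixes $i$ if $\ang{t,A,i}\in s$, and moves $i$ out of $J$ if $\ang{t,A,i}\in v\bez s$. Define $\pi\ang{t,A,i}=\ang{\pi\circ t,A,h_{tA}(i)}$ by induction on rank. By induction, $\pi$ permutes each $I_\eta$ and is the identity on $s$. Clearly $\pi[v\bez s]\cap w=\pu$.
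\end{proof}

The following is the key property of the forcing. It will be established in Sections \ref{hulls}--\ref{almost}.

\begin{theorem}\label{K}
Let $s\sq I$ be countable and closed, and let $\ang{D_r}_{r\in\dn}$ be a ROD family of open dense subsets of $\dP_s$. Then for any $p_0\in\dP_s$ there is a condition $q\le p_0$ in $\dP_s$ which belongs to $D_r$ for almost all $r$.
\end{theorem}

The proof goes by induction on $\hgt s$. The case $s=\pu$ is trivial.

\begin{blanket}\label{ba}
In Sections \ref{hulls}--\ref{almost}, $s\ne\pu$ is a countable closed set, and Theorem~\ref{K} holds for all countable closed sets of smaller height. We fix an enumeration of $s$ and use it to code conditions in $\dP_s$ by reals. All conditions considered belong to $\dP_s$.
\end{blanket}

\section{Hulls and saturated conditions}\label{hulls}

If $K\sq\dn$ is compact then let $\Nb(K)$ be the set of all clopen sets $C\supseteq K$. Thus $K\sq L$ implies $\Nb(L)\sq\Nb(K)$. A \emph{test} is a Borel map $\cC$ which assigns to each real $r$ a set $\cC(r)$ of clopen subsets of $\dn$. Say that a compact set $K$ \emph{passes} $\cC(r)$ if $\Nb(K)\sq\cC(r)$. In this case any larger compact set passes $\cC(r)$ as well.

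Say that a compact set $K$ is \emph{$\xi$-new over} a condition $p$ if
\[
K\sq\dom q(\xi)\bez\dom p(\xi)\quad\text{for some condition } q\le p.
\]
If $p'\le p$, then any set $\xi$-new over $p'$ is $\xi$-new over $p$.

The next lemma says that, after a suitable extension, almost any instance of a given test which can be passed by a new set is already passed by an old one.

\begin{lemma}\label{hull}
Let $p\in\dP_s$, $\xi\in s$, and let $\cC$ be a test. There are a condition $p'\le p$, compact sets $L_m\sq\dom p'(\xi)$ for $m<\om$, and a Borel null set $Z$, with the following property. If $r\notin Z$ and some set $\xi$-new over $p'$ passes $\cC(r)$, then some $L_m$ passes $\cC(r)$.
\end{lemma}

\begin{proof}
Let $u=u(\xi)$. Say that a condition $q\in\dP_u$ \emph{accepts} a real $r$ if there is a function $f\in\dQ$, $f\sq R_\xi(q)$, whose domain is compact, is disjoint from $\dom p(\xi)$, and passes $\cC(r)$. By \eqref{mono}, acceptance is inherited by stronger conditions. Hence the sets
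\[
E_r=\{q\in\dP_u:q\text{ accepts }r\text{, or no extension of $q$ in $\dP_u$ accepts }r\}
\]
form a ROD family of open dense subsets of $\dP_u$. As $\hgt u<\hgt s$, Assumption~\ref{ba} provides a condition $q_0\le p\res u$ in $\dP_u$ which belongs to $E_r$ for almost all $r$.

Let $B$ be the set of all reals accepted by $q_0$. By (S3) and Luzin's theorem there are compact sets $H_m\sq B$, $m<\om$, which cover almost all of $B$, and for each $m$ there is a continuous map assigning to every $r\in H_m$ codes of a function $f_{mr}$ and of its compact domain $K_{mr}$, which witness that $q_0$ accepts $r$. The \emph{hulls}
\[
L_m=\bigcup_{r\in H_m}K_{mr}
\]
are projections of compact sets, hence they are compact. They are disjoint from $\dom p(\xi)$.

The functions $f_{mr}$ may disagree with each other, so we make a selection. Given $y\in\bigcup_mL_m$, take the least $m$ with $y\in L_m$. Then take the lexicographically least $r$ in the non-empty compact set $\{r\in H_m:y\in K_{mr}\}$, and put $f(y)=f_{mr}(y)$. As $m$ and $r$ are Borel functions of $y$, the graph of $f$ is analytic. Thus $f\in\dQ$ and $f\sq R_\xi(q_0)$.

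Let $p'$ be equal to $q_0$ on $u$, let $p'(\xi)=p(\xi)\cup f$, and let $p'$ be equal to $p$ elsewhere. Then $p'\le p$, and $p'$ is a condition by \eqref{mono}. Let $Z$ be a Borel null set containing $B\bez\bigcup_mH_m$ and all $r$ with $q_0\notin E_r$.

Suppose that $r\notin Z$, $q\le p'$, and a compact set $K\sq\dom q(\xi)\bez\dom p'(\xi)$ passes $\cC(r)$. The function $q(\xi)\res K$ witnesses that the extension $q\res u$ of $q_0$ accepts $r$. Since $q_0\in E_r$, we conclude that $r\in B$, and then $r\in H_m$ for some $m$. Now $L_m\supseteq K_{mr}$ passes $\cC(r)$.
\end{proof}

\begin{definition}\label{sat}
Let $M$ be a small model. A condition $p\in\dP_s$ is \emph{saturated over} $M$ if $p$ and the enumeration of $s$ are definable in $\rW$ from parameters in $M$, and for each $\xi\in s$ there are compact sets
\[
L_{\xi0}\sq L_{\xi1}\sq L_{\xi2}\sq\dots\sq\dom p(\xi)
\]
such that
\begin{enumerate}
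\item[$(*)$] if $\cC$ is a test coded in $M$, $r$ is random over $M$, and some set $\xi$-new over $p$ passes $\cC(r)$, then some $L_{\xi m}$ passes $\cC(r)$.
\end{enumerate}
\end{definition}

The next lemma is the only place where $\kappa$ has to be Mahlo rather than just inaccessible.

\begin{lemma}\label{exsat}
For any $p_0\in\dP_s$ and any real $z$ there are a small model $M$ containing $z$ and a condition $p\le p_0$ saturated over $M$.
\end{lemma}

\begin{proof}
We may assume that the enumeration of $s$ is $\OD(z)$ and that $p_0$ has a code in $\rL[z]$. Call a real $y$ a \emph{response} to a real $x$ in the following two cases:
\begin{itemize}
\item $x$ codes a triple $p,\xi,\cC$, and $y$ codes $p'$, $\ang{L_m}_{m<\om}$, $Z$ as in Lemma~\ref{hull};
\item $x$ codes a decreasing $\om$-sequence in $\dP_s$, and $y$ codes its union.
\end{itemize}
This relation is $\OD(z)$, and every $x$ of either kind has a response.

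Each model $\rL[G\res\beta]$, $\beta<\kappa$, contains only countably many reals. Hence there is a club of ordinals $\alpha<\kappa$ such that the reals of $\bigcup_{\beta<\alpha}\rL[G\res\beta]$ include $z$, and include a response to each of them which has one. By the $\kappa$-chain condition this club has a club subset in $\rL$. Therefore it contains some $\alpha$ inaccessible in $\rL$.

Let $M=\rL[G\res\alpha]$. Each real of $M$ belongs to $\rL[G\res\beta]$ for some $\beta<\alpha$, and $M$ satisfies $2^{\aleph_0}=\om_1=\alpha$. Thus each $x\in M$ of either kind has a response in $M$. Moreover, the restriction of the response relation to the reals of $M$ belongs to $M$ by (S2).

Working in $M$, enumerate the codes of all pairs $\ang{\xi,\cC}$, where $\xi\in s$ and $\cC$ is a test, in length $\alpha$. Still in $M$, define a sequence of codes of decreasing conditions $p_\gamma$, $\gamma<\alpha$, beginning with a code of $p_0$. To get $p_{\gamma+1}$, choose a response to the triple formed by $p_\gamma$ and the $\gamma$th pair. If $\gamma$ is a limit ordinal, choose a response to a cofinal $\om$-subsequence of the earlier conditions.

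In $\rW$ the ordinal $\alpha$ is countable. So the union $p$ of all $p_\gamma$ is a condition below each of them, and it is definable from parameters in $M$. Given $\xi\in s$, there are only countably many compact sets $L_m$ supplied by the responses at the steps which deal with $\xi$. Enumerate them in an $\om$-sequence, and let $L_{\xi m}$ be the union of its first $m$ terms.

To check $(*)$, let $\ang{\xi,\cC}$ be the $\gamma$th pair. A real random over $M$ avoids the null set $Z$ of step $\gamma$, since $Z$ is coded in $M$. And a set $\xi$-new over $p$ is $\xi$-new over $p_{\gamma+1}$. It remains to apply the property stated in Lemma~\ref{hull}.
\end{proof}

\section{Gluing conditions and forcing compact sets apart}\label{glu}

\begin{definition}
Let $p\in\dP_s$. A \emph{$p$-code} is a real $c$ which codes a condition $q^c\le p$ together with compact sets $K^c_{\xi j}$, for $\xi\in s$ and $j<\om$, such that
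\[
\dom q^c(\xi)\bez\dom p(\xi)=\bigcup_{j<\om}K^c_{\xi j}\quad\text{for all }\xi\in s.
\]
Two $p$-codes $c,c'$ are \emph{disjoint} if $K^c_{\xi j}\cap K^{c'}_{\xi j'}=\pu$ for all $\xi,j,j'$.
\end{definition}

Every extension of $p$ has a $p$-code, by the definition of the order on $\dQ$.

\begin{lemma}\label{glue}
Let $H\sq\dn$ be a non-empty compact set, and let $r\mapsto c(r)$ be a continuous map from $H$ to $p$-codes, such that $c(r),c(r')$ are disjoint whenever $r\ne r'$. Then the conditions $q^{c(r)}$, $r\in H$, have a common extension in $\dP_s$.
\end{lemma}

\begin{proof}
Let $q$ be their union, and fix $\xi\in s$. By the disjointness, $q(\xi)$ is a function. Its graph is analytic because $c$ is continuous. Each set $\{\ang{r,y}:r\in H\land y\in K^{c(r)}_{\xi j}\}$ is compact. Therefore
\[
Y(H')=\bigcup_{j<\om}\ \bigcup_{r\in H'}K^{c(r)}_{\xi j}
\]
is $\sigma$-compact for every $\sigma$-compact $H'\sq H$. Now
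\[
\dom q(\xi)=\dom p(\xi)\cup Y(H)\quad\text{and}\quad
\dom q(\xi)\bez\dom q^{c(r)}(\xi)=Y(H\bez\{r\}).
\]
Thus $q(\xi)\in\dQ$ and $q(\xi)\le q^{c(r)}(\xi)$ for all $r\in H$. Finally $q$ is a condition by \eqref{mono}.
\end{proof}

For the rest of this section, let $p$ be saturated over $M$, with sets $L_{\xi m}$ as in Definition~\ref{sat}. Let $\dC=\Col(\om,{<}\beta)$, $\beta<\kappa$. Let $\dot c\in M$ be a $(\dB\times\dC)$-name such that $\dot c[r,g]$ is a $p$-code whenever $r$ is random over $M$ and $g\sq\dC$ is generic over $M[r]$. We write $\Vdash_r$ for $\dC$-forcing over $M[r]$, and $\dot K_{\xi j}$ for the name of the corresponding compact set coded by $\dot c$. If $C$ is clopen, then $\dot K_{\xi j}\sq C$ and $\dot K_{\xi j}\cap C=\pu$ are absolute statements about the code.

\begin{lemma}\label{apart}
Let $r$ be random over $M$, $\sigma\in\dC$, $\xi\in s$, and $j<\om$.
\begin{enumerate}
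\item[\rm(i)] There is $m$ such that for every clopen $C\supseteq L_{\xi m}$ some $\tau\le\sigma$ satisfies $\tau\Vdash_r\dot K_{\xi j}\sq C$.
\item[\rm(ii)] For every $m$ there are a clopen $C\supseteq L_{\xi m}$ and $\tau\le\sigma$ such that $\tau\Vdash_r\dot K_{\xi j}\cap C=\pu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pick a filter $g\sq\dC$ generic over $M[r]$ with $\sigma\in g$. Let $K$ be the value of $\dot K_{\xi j}$ under $r,g$. Then $K$ is $\xi$-new over $p$.

(i) Any $\dB$-name of a subset of a countable set is given by a Borel function. Hence there is a test $\cC$, coded in $M$, such that
\[
\cC(r')=\{C\text{ clopen}:\exists\tau\le\sigma\ (\tau\Vdash_{r'}\dot K_{\xi j}\sq C)\}
\]
for all $r'$ random over $M$. Each true inclusion $K\sq C$ is forced by some $\tau\le\sigma$ in $g$. Thus $K$ passes $\cC(r)$. By $(*)$ some $L_{\xi m}$ passes $\cC(r)$, as required.

(ii) The compact sets $K$ and $L_{\xi m}\sq\dom p(\xi)$ are disjoint. Separate them by a clopen set $C$, and take $\tau\le\sigma$ in $g$ which forces this.
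\end{proof}

Note that if (i) holds for $m$ then it holds for all larger numbers. Thus the same set $L_{\xi m}$ can serve simultaneously for most reals $r$.

\section{Meeting almost all dense sets}\label{almost}

Here \textbf{we complete the proof of Theorem~\ref{K}.} It suffices to show that, for any $p_0\in\dP_s$ and $0<\ve<\frac12$, there is $q\le p_0$ which belongs to $D_r$ for all $r$ outside a set of measure at most $2\ve$. Indeed we can then apply this repeatedly, with $\ve$ tending to $0$, and take a lower bound.

Let the family $\ang{D_r}_{r\in\dn}$ be $\OD(z)$. Take a small model $M\ni z$ and $p\le p_0$ saturated over $M$, by Lemma~\ref{exsat}. The formula
\[
\text{$c$ is a $p$-code and }q^c\in D_r
\]
can be written with parameters in $M$, and it has a solution $c$ for every $r$. Let $\dC$ and $\dot c$ be given by Lemma~\ref{names} for this formula. We use the notation of Section~\ref{glu}. Let $\Omega$ be the set of all reals random over $M$.

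We'll choose a generic filter $g(r)$ for each $r\in\Omega$ so that the codes $\dot c[r,g(r)]$ are pairwise disjoint for most $r$. There are countably many \emph{tasks}, of two kinds:
\begin{enumerate}
\item[(A)] a $\dB$-name $\dot E\in M$ of a dense subset of $\dC$, taken in the form of a subset of $\dB\times\dC$;
\item[(B)] a tuple $\ang{\xi,j,j',U,U'}$, where $\xi\in s$, $j,j'<\om$, and $U,U'\sq\dn$ are disjoint clopen sets.
\end{enumerate}
Enumerate the tasks, and also the set $\dC$, in type $\om$. We define ROD maps $\sigma_n:\Omega\to\dC$ with $\sigma_{n+1}(r)\le\sigma_n(r)$, and sets $X_n\sq\Omega$ of measure at most $2^{-n-1}\ve$. Let $\sigma_0(r)$ be the empty condition. Whenever an element of $\dC$ is chosen below, we take the first suitable one. Hence all maps and sets in the construction are ROD, and therefore measurable.

\medskip
\textbf{The $n$th task is of kind (A).} Choose $\sigma_{n+1}(r)\le\sigma_n(r)$ in $\dot E[r]$, and put $X_n=\pu$.

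\medskip
\textbf{The $n$th task is $\ang{\xi,j,j',U,U'}$.} For $r\in\Omega$, let $m(r)$ be the least number given by Lemma~\ref{apart}(i) for $\sigma_n(r),\xi,j$. Fix $m$ so large that $\{r:m(r)>m\}$ has measure at most $2^{-n-2}\ve$.

Let $C_0\supseteq C_1\supseteq\dots$ be clopen sets with intersection $L_{\xi m}$. By compactness, each clopen superset of $L_{\xi m}$ includes some $C_k$. So by Lemma~\ref{apart}(ii), for each $r\in\Omega$ there is a least number $k(r)$ such that some $\tau\le\sigma_n(r)$ satisfies $\tau\Vdash_r\dot K_{\xi j'}\cap C_{k(r)}=\pu$. Fix $k$ so large that $\{r:k(r)>k\}$ has measure at most $2^{-n-2}\ve$. Put
\[
X_n=\{r\in\Omega:m(r)>m\ \lor\ k(r)>k\}.
\]
As $U\cap U'=\pu$, we can choose $\sigma_{n+1}(r)\le\sigma_n(r)$ so that
\begin{equation}\label{two}
\begin{aligned}
&\sigma_{n+1}(r)\Vdash_r\dot K_{\xi j}\sq C_k &&\text{for } r\in(\Omega\cap U)\bez X_n,\\
&\sigma_{n+1}(r)\Vdash_r\dot K_{\xi j'}\cap C_k=\pu &&\text{for } r\in(\Omega\cap U')\bez X_n.
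\end{aligned}
\end{equation}
For all other $r$ let $\sigma_{n+1}(r)=\sigma_n(r)$. This ends the construction.

\medskip
If $r\in\Omega$, then the filter $g(r)$ generated by the conditions $\sigma_n(r)$ is generic over $M[r]$, thanks to the tasks (A). Therefore $c(r)=\dot c[r,g(r)]$ is a $p$-code and $q^{c(r)}\in D_r$. The map $r\mapsto c(r)$ is ROD by (S1). By (S3) and Luzin's theorem it is continuous on a compact set $H\sq\Omega\bez\bigcup_nX_n$ of measure at least $1-2\ve$.

Let $r\ne r'$ belong to $H$, and let $\xi\in s$ and $j,j'<\om$. Pick disjoint clopen sets $U\ni r$ and $U'\ni r'$. By \eqref{two} for the task $\ang{\xi,j,j',U,U'}$, some clopen set includes $K^{c(r)}_{\xi j}$ and misses $K^{c(r')}_{\xi j'}$. Thus the codes $c(r)$ and $c(r')$ are disjoint.

By Lemma~\ref{glue} there is a condition $q$ below all $q^{c(r)}$, $r\in H$. Then $q\le p_0$, and $q\in D_r$ for all $r\in H$ since the sets $D_r$ are open.
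\hfill$\square$ (Theorem~\ref{K})

\medskip
Assumption~\ref{ba} is now justified for every non-empty countable closed set $s$. So the lemmas of Sections \ref{hulls} and \ref{glu} hold for all such $s$.

\section{The model: proof of Theorem~\ref{T1}}

Let $\cG\sq\dP$ be generic over $\rW$. By Lemma~\ref{basic}(i), every $\om$-sequence of elements of $\rW$ in $\rW[\cG]$ belongs to $\rW$. In particular the two models have the same reals and the same $\om_1=\kappa$. By Lemma~\ref{basic}(ii), $\cG\cap\dP_s$ is $\dP_s$-generic over $\rW$ for every closed set $s\in\rW$.

\begin{definition}
Let $s\ne\pu$ be a countable closed set. An \emph{$s$-name} is a set $\dot B\sq\dP_s\times\dn$, ROD in $\rW$, such that if $\ang{p,x}\in\dot B$ and $q\le p$ in $\dP_s$ then $\ang{q,x}\in\dot B$. Its value is
\[
\dot B[\cG]=\{x:\exists p\in\cG\ (\ang{p,x}\in\dot B)\}.
\]
Let $\Gamma$ be the set of the values of all $s$-names, for all such $s$. Our model is
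\[
\gN=\rL(\Gamma)\sq\rW[\cG].
\]
\end{definition}

The set $\Gamma$ contains all ROD sets of reals of $\rW$, in particular all singletons. So $\gN$ is a model of $\ZF$ containing all reals of $\rW[\cG]$, and $\om_1^\gN=\kappa$.

The set $\Gamma$ is also closed under countable joins $\ang{B_n}_{n<\om}\mapsto\{\ang{n,x}:x\in B_n\}$. Indeed a sequence of $s_n$-names of the sets $B_n$ belongs to $\rW$, is ROD there by (S1), and yields a $(\bigcup_ns_n)$-name of the join. Hence every $\om$-sequence of elements of $\Gamma$ in $\rW[\cG]$ belongs to $\gN$. It also follows that in $\gN$ there is a map of $\mathrm{Ord}\times\Gamma$ onto $\gN$, definable from $\Gamma$.

\begin{lemma}
$\gN$ satisfies $\DC$.
\end{lemma}

\begin{proof}
By means of the map just mentioned, it suffices to treat a relation $S\in\gN$ on a set $\theta\times\Gamma$, where $\theta$ is an ordinal, such that every element has an $S$-successor. In $\rW[\cG]$ choose an $S$-chain $\ang{\gamma_n,B_n}_{n<\om}$, where each $\gamma_{n+1}$ is the least ordinal which occurs in a successor of $\ang{\gamma_n,B_n}$. The sequence $\ang{B_n}_{n<\om}$ belongs to $\gN$, and the chain is definable from this sequence, $\gamma_0$ and $S$.
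\end{proof}

\begin{lemma}\label{allsets}
Every set $X\sq\dn$ in $\gN$ belongs to $\Gamma$.
\end{lemma}

\begin{proof}
We have $X=\{x:\gN\models\varphi(x,B,\Gamma,\gamma)\}$ for a formula $\varphi$, an ordinal $\gamma$, and $B=\dot B[\cG]$, where $\dot B$ is an $s$-name. Let $\dot\Gamma$ be the canonical name of $\Gamma$; it is OD in $\rW$. Let $\psi(x)$ be the forcing statement $\rL(\dot\Gamma)\models\varphi(x,\dot B,\dot\Gamma,\gamma)$.

A symmetry $\pi$ sends each $s'$-name to a $\pi[s']$-name, because the countable map $\pi\res s'$ is ROD. Hence all symmetries preserve $\dot\Gamma$. Those equal to the identity on $s$ preserve $\dot B$ as well, and so they preserve $\psi(x)$.

We claim that if $p\in\dP$ forces $\psi(x)$ then so does $p\res s$. Otherwise some $q\le p\res s$ in $\dP$ forces $\neg\,\psi(x)$. By Lemma~\ref{sym} there is a symmetry $\pi$, equal to the identity on $s$, with $|\pi p|\cap|q|\sq s$. As $(\pi p)\res s=p\res s$, the conditions $\pi p$ and $q$ are compatible by Lemma~\ref{basic}(ii). But $\pi p$ forces $\psi(x)$, a contradiction.

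Thus $X$ is the value of $\{\ang{p,x}\in\dP_s\times\dn:p\text{ $\dP$-forces }\psi(x)\}$. This set is ROD in $\rW$, so it is an $s$-name.
\end{proof}

\begin{lemma}
$\gN$ satisfies $\Unif$.
\end{lemma}

\begin{proof}
Let $P\sq\dn\times\dn$ belong to $\gN$. Identifying pairs of reals with reals, we have $P=\dot P[\cG]$ for an $s$-name $\dot P$, by Lemma~\ref{allsets}. Let $t$ enumerate $s$, and consider the index $\xi=\ang{t,A,0}$, where
\[
A=\{\ang{p\circ t,x,y}:\ang{p,\ang{x,y}}\in\dot P\}.
\]
Then $R_\xi(p)=\{\ang{x,y}:\ang{p\res s,\ang{x,y}}\in\dot P\}$ for all $p\in\dP$. Hence $P=\bigcup_{p\in\cG}R_\xi(p)$, and so $F=\bigcup_{p\in\cG}p(\xi)$ is a function included in $P$. It has an obvious $(s\cup\{\xi\})$-name, and therefore $F\in\gN$.

Let $\ang{x,y}\in P$, and take $p\in\cG$ with $\ang{x,y}\in R_\xi(p)$. If $q\le p$ and $x\notin\dom q(\xi)$, then adding the pair $\ang{x,y}$ to $q(\xi)$ yields a stronger condition, by \eqref{mono}. By genericity $x\in\dom F$. Thus $F$ uniformizes $P$.
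\end{proof}

\begin{lemma}
$\gN$ satisfies $\LM$.
\end{lemma}

\begin{proof}
Let $B=\dot B[\cG]$, where $\dot B$ is an $s$-name. In $\rW$, let $D_r$ consist of all $q\in\dP_s$ such that either $\ang{q,r}\in\dot B$, or $\ang{q',r}\notin\dot B$ for all $q'\le q$. This is a ROD family of open dense sets. By Theorem~\ref{K}, some $q\in\cG\cap\dP_s$ belongs to $D_r$ for almost all $r$. Then $B$ coincides, off a Borel null set, with the set $\{r:\ang{q,r}\in\dot B\}$. The latter is measurable in $\rW$ by (S3). The Borel sets which witness all this are coded by reals, so $B$ is measurable in $\gN$.
\end{proof}

\begin{lemma}
$\gN$ satisfies $\PSP$.
\end{lemma}

\begin{proof}
We argue in $\rW$. Let $\dot B$ be an $s$-name, $\OD(z)$ for a real $z$, and let $p_0\in\dP_s$. We find an extension of $p_0$ which forces that the value of $\dot B$ either is countable or has a perfect subset. Take a small model $M\ni z$ and $p\le p_0$ saturated over $M$. The condition $p$ forces that the value of $\dot B$ is included in
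\[
X=\{x:\exists q\le p\ (\ang{q,x}\in\dot B)\}.
\]
So we may assume that $X$ is uncountable.

Then for every real $r$ there are a $p$-code $c$ and a real $x\notin M[r]$ with $\ang{q^c,x}\in\dot B$. Lemma~\ref{names} provides a forcing $\dC$ and names $\dot c,\dot x$ of such reals. Fix one real $r$ random over $M$.

We claim that if $g\times g'$ is $(\dC\times\dC)$-generic over $M[r]$, then the codes $\dot c[r,g]$ and $\dot c[r,g']$ are disjoint. Fix $\xi,j,j'$ and $\sigma,\sigma'\in\dC$. Take $m$ by Lemma~\ref{apart}(i) for $\sigma,\xi,j$. By Lemma~\ref{apart}(ii) there are a clopen $C\supseteq L_{\xi m}$ and $\tau'\le\sigma'$ with $\tau'\Vdash_r\dot K_{\xi j'}\cap C=\pu$. By the choice of $m$ there is $\tau\le\sigma$ with $\tau\Vdash_r\dot K_{\xi j}\sq C$. Thus the pairs $\ang{\tau,\tau'}$ which force these two statements for some clopen $C$ form a dense set. This set belongs to $M[r]$, and the claim follows. For such $g,g'$ we also have $\dot x[r,g]\ne\dot x[r,g']$, since a real common to $M[r][g]$ and $M[r][g']$ belongs to $M[r]$.

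The usual splitting construction yields conditions $\tau_e\in\dC$, $e\in2^{<\om}$, decreasing along branches, with two properties. First, $\tau_e$ decides the first $n$ digits of $\dot c$ and $\dot x$ over $M[r]$, where $n$ is the length of $e$. Second, the filters $g_a$, $a\in\dn$, generated by $\{\tau_{a\res n}:n<\om\}$ are pairwise mutually generic over $M[r]$.

The maps $c(a)=\dot c[r,g_a]$ and $x(a)=\dot x[r,g_a]$ are then continuous, the codes $c(a)$ are pairwise disjoint, and the reals $x(a)$ are pairwise different. By Lemma~\ref{glue} there is a condition $q$ below all $q^{c(a)}$. It forces that the perfect set $\{x(a):a\in\dn\}$ is included in the value of $\dot B$.
\end{proof}

\hfill$\square$ (Theorem~\ref{T1})

\section{The lower bounds: proof of Theorem~\ref{T2}}

\textbf{We argue in $\ZF+\DC$}, under the hypotheses of Theorem~\ref{T2}. Then $\om_1$ is regular and every well-orderable set of reals is countable. Therefore $\om_1$ is inaccessible in every inner model of $\ZFC$. If a real $w$ codes a well-ordering of $\om$, then $|w|$ denotes its order type.

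\medskip
(i) Let $C\in\rL$ be a club in $\om_1$. By $\Unif$ there is a function $F$ which sends each code $w$ of a well-ordering to a code $F(w)$ with $|w|<|F(w)|\in C$. Let $M=\rL[E]$, where $E=\{\ang{w,k}:F(w)(k)=1\}$ is used as a predicate. This is a model of $\ZFC$ closed under $F$. The ordinal $\alpha=\om_1^M$ is countable, and by the closure under $F$ it is a limit of elements of $C$. So $\alpha\in C$. As $\alpha$ is regular in $M$, it is regular in $\rL$. Thus in $\rL$ the regular cardinals are stationary in the inaccessible cardinal $\om_1$.

\medskip
(ii) Assume $\BP$, and suppose towards the contrary that $0^\#$ does not exist. By $\Unif$ there is a function $F$ which sends each real $x$ to a code of the countable ordinal $\om_1^{\rL[x]}$. If $\om\le\lambda<\om_1$ and $g\in\lambda^\om$, then let $x_g$ be the real which codes the relation $\{\ang{m,n}:g(m)<g(n)\}$. Let $T$ consist of all tuples $\ang{\lambda,\sigma,k,i}$, where $\sigma\in\lambda^{<\om}$, such that $F(x_g)(k)=i$ for comeager many $g\in\lambda^\om$ extending $\sigma$.

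Put $M=\rL[T]$ and $\lambda=\aleph_\om^M<\om_1$. By Jensen's covering theorem \cite{dj}, if $0^\#$ does not exist then $\rL$ correctly computes the successor of every singular cardinal. Applying this in $M$, we get $(\lambda^+)^M=(\lambda^+)^\rL$.

The space $\lambda^\om$ is homeomorphic to the Baire space, so all its subsets have the Baire property. Hence comeager many $g\in\lambda^\om$ are $\Col(\om,\lambda)$-generic over $M$ and satisfy
\[
F(x_g)(k)=i\iff\exists n\ (\ang{\lambda,g\res n,k,i}\in T)\qquad\text{for all }k,i.
\]
Take such a $g$. Then $F(x_g)\in M[g]$, so that $\om_1^{\rL[x_g]}$ is countable in $M[g]$. On the other hand $\lambda$ is countable in $\rL[x_g]$, and hence
\[
\om_1^{\rL[x_g]}\ge(\lambda^+)^\rL=(\lambda^+)^M=\om_1^{M[g]}.
\]
This is a contradiction.
\hfill$\square$ (Theorem~\ref{T2})

\end{document}
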